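\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathsf{E}}
\newcommand{\Pb}{\mathsf{P}}
\newcommand{\oo}{{\bf o}}
\newcommand{\tp}{^{\mathsf T}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lin}{span}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\Huge\bf Saturated Lattice Packings of}
\smallskip
\centerline{\Huge\bf All High-Dimensional Convex Bodies}

\vspace{0.8cm}
\centerline{\begin{minipage}{13.4cm}
{\bf Abstract.} In 1972, Butler showed that the lattice packing-covering constant of an $n$-dimensional centrally symmetric convex body is at most $2+o(1)$. This paper proves the bound $2-(1-o(1))\log n/n$, uniformly in the body. Consequently, in all sufficiently high dimensions, every convex body has a lattice packing which leaves no room for a further translate.
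\end{minipage}}

\bigskip\noindent
2020 {\it Mathematics Subject Classification}: 11H06, 11H31, 52A23, 52C17.

\medskip\noindent
{\bf Keywords:} lattice; deep hole; packing-covering constant; saturated packing.

\section{Introduction}

A {\it lattice} $\Lambda$ in the Euclidean space $\E^n$ is a group generated by $n$ linearly independent vectors. For a convex body $C$, the family $C+\Lambda$ is a {\it packing} if its members have disjoint interiors, and a {\it covering} if their union is $\E^n$. In both cases its {\it density} is the volume of $C$ divided by the determinant of $\Lambda$.

Suppose that $C$ is symmetric about the origin $\oo$. Its {\it packing-covering constant}, which goes back to C. A. Rogers \cite{Ro50} in 1950, is
$$\gamma^*(C)=\min\big\{\gamma:\ C+\Lambda\text{ is a packing and }\gamma C+\Lambda\text{ is a covering for some lattice }\Lambda\big\}.$$
For the unit ball $B^n$ the value is known when $n\le6$; the last case is due to S. Ahrend and A. Sch\"urmann \cite{AS}. Recently Y. Li and C. Zong \cite{LZ} improved the upper bounds in dimensions $7$ to $10$ and found that $E_8$ is not optimal (see also \cite{AD}). The classical bounds in arbitrary dimension are collected in Table 1.

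\begin{table}[ht]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|}
\hline Bodies & all $C$ & all $C$ & $B^n$\\
\hline Upper bound & $3$ & $2+o(1)$ & $\sqrt{21}/2$\\
\hline Authors & C. A. Rogers \cite{Ro50} & G. J. Butler \cite{Bu} & M. Henk \cite{He}\\
\hline
\end{tabular}

\vspace{0.3cm}
\centerline{Table 1. Classical upper bounds for $\gamma^*$.}
\end{table}

None of these bounds is below $2$, and $2$ is the critical value. A packing is called {\it saturated} if no further translate of the body can be added to it. The body $C$ has a saturated lattice packing exactly when $\gamma^*(C)<2$. If $\gamma^*(C)\ge2$, a second copy of any lattice packing of $C$ fits into the holes of the first one and doubles its density. This leads to the following question.

\begin{problem}[see Zong \cite{Zo02,Zo07}]
Is there a centrally symmetric convex body $C$ with $\gamma^*(C)\ge2$?
\end{problem}

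Our main result shows that there is none in high dimensions.

\begin{theorem}
Uniformly over all $n$-dimensional centrally symmetric convex bodies $C$,
$$\gamma^*(C)\le2-\big(1-o(1)\big)\frac{\log n}{n}.$$
\end{theorem}

We deduce it from a statement about the two densities of a single lattice.

\begin{theorem}
Let $\varepsilon>0$ and $n\ge n_0(\varepsilon)$. For every $n$-dimensional centrally symmetric convex body $C$ there are a lattice $\Lambda$ and a number $\gamma$ such that $C+\Lambda$ is a packing of density at least $n^{3/2-\varepsilon}2^{-n}$ and $\gamma C+\Lambda$ is a covering of density at most $n^{1+\varepsilon}$.
\end{theorem}

The qualitative conclusion does not need symmetry.

\begin{theorem}
There is an absolute constant $n_0$ such that every convex body of dimension $n\ge n_0$ has a saturated lattice packing.
\end{theorem}

\begin{remark}
Packings and coverings have mostly been studied separately. W. M. Schmidt \cite{Sc63} obtained lattice packings of density $cn2^{-n}$ for every $C$, and B. Klartag \cite{Kl25} obtained $cn^22^{-n}$ for balls. Every convex body has a lattice covering of density $O(n^2)$ by O. Ordentlich, O. Regev and B. Weiss \cite{ORW}. This was lowered to $n(\log n)^{1+o(1)}$ by H. Li and X. Liu \cite{LL} and to $O(n\log n)$ in \cite{OA}. These results use different lattices for the two purposes, so they do not bound $\gamma^*(C)$.
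\end{remark}

\begin{remark}
The exponent $1$ of the covering density in Theorem 2 is optimal \cite{CFR}. Since $C$ has a lattice packing of density at least $\gamma^*(C)^{-n}$, the order $\log n/n$ in Theorem 1 is also optimal, unless lattice sphere packings beat $2^{-n}$ by more than every power of $n$. We do not compute $n_0$, and we do not settle Problem 1 in the dimensions below it.
\end{remark}

The proof starts with a random lattice which has about $n^{3/2-\varepsilon}$ points in $2C$ and which covers space many times over with a slightly smaller body. A linear map close to the identity then pushes all these short vectors out of $2C$. Deforming a body relative to a random lattice is the idea of Klartag \cite{Kl25}, who used a stochastically evolving ellipsoid; here we use one explicit matrix. For the covering we use the lamination method of Rogers \cite{Ro59}, applied to a Boolean cube of sections as in Li and Liu \cite{LL}.

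The main difficulty is that the short vectors determine the lattice. No randomness is left to show that the deformation opens no hole. We therefore split the matrix into parts, each depending on fewer than $n$ short vectors. Near every point of space we then find many lattice points which are linearly independent of each part separately. Convexity does the rest.

\section{Preliminaries}

We fix $0<\varepsilon<1/10$ and assume that $n$ is large. The letter $c$ denotes positive absolute constants which may change from line to line. All estimates are uniform in the body, and {\it w.h.p.}\ means with probability $1-o(1)$. We write $|x|$ for the Euclidean length, $\|M\|$ for the operator norm, $\|x\|_K$ for the norm with unit ball $K$, and $\preceq$ for the order of symmetric matrices. A probability measure is {\it isotropic} if it has mean $\oo$ and identity covariance. A convex body is isotropic if its uniform measure is.

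Standard facts on convex bodies, Gaussian vectors and Poisson processes can be found in \cite{Sch}, \cite{LT} and \cite{LP}.

\subsection{Known results}

\begin{lemma}[see Lov\'asz and Vempala \cite{LV}]
A real log-concave random variable with standard deviation $\sigma$ has density at most $1/\sigma$, and it differs from its mean by more than $t\sigma$ with probability $O(e^{-t})$. An isotropic log-concave density on $\E^s$ is at least $2^{-8s}$ on $\frac19B^s$. An isotropic convex body in $\E^n$ lies between $B^n$ and $(n+1)B^n$.
\end{lemma}

\begin{lemma}[Klartag \cite{Kl23}]
Let $\mu$ be a log-concave probability measure on $\E^n$ whose covariance matrix has norm $O(1)$. Then ${\rm Var}_\mu f\le O(\log n)\int|\nabla f|^2d\mu$ for all smooth $f$.
\end{lemma}

We need two consequences. First, a $1$-Lipschitz function differs from its mean by more than $t\sqrt{\log n}$ with probability $O(e^{-ct})$ (Gromov and Milman \cite{GrM}). Second, the quadratic Wasserstein distance satisfies $W_2(\mu,\nu)\le2\|\mu-\nu\|_{\dot H^{-1}(\mu)}$ (Peyre \cite{Pe}). Hence, for probability measures $\nu$,
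\begin{equation}\label{W2}
d\nu/d\mu=O(1)\quad\Longrightarrow\quad W_2(\mu,\nu)=O\big(\sqrt{\log n}\big).
\end{equation}

\begin{lemma}[Giannopoulos and Milman \cite{GM}]
If $K\subset\E^n$ is symmetric and isotropic, the mean of $\|\cdot\|_K$ over the unit sphere is $O(n^{-1/10}\log^{2/5}n)$. Hence, by the dual Sudakov inequality, $B^n$ is covered by $\exp\big(O(t^{-2}n^{4/5}\log n)\big)$ translates of $tK$ with centers in $B^n$.
\end{lemma}

\subsection{A random laminated lattice}

Theorem 2 is invariant under linear maps, so we assume that $K=2C$ is isotropic. Put
\begin{gather*}
V=n^{3/2-\varepsilon},\qquad s=\lceil8\log\log n\rceil,\qquad h=n-s,\qquad d=\log^2n,\qquad \rho=1/d,\\
k=\lfloor n/\log^3n\rfloor,\qquad m=\lfloor n/\log^5n\rfloor .
\end{gather*}
We shall often use that $\rho^{s}=n^{-o(1)}$, $n^{s}=e^{o(d)}$ and $n^{sk}=e^{o(n)}$.

Write $\E^n=\E^h\times\E^s$ and call the two factors {\it horizontal} and {\it vertical}. For $E\subset\E^n$ and $a\in\E^s$, let $E^a\subset\E^h$ be the section of $E$ at height $a$. For a multiple $v$ of the Lebesgue measure of $\E^h$, define
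$$\vol(E)=\rho^{-s}\int v(E^a)\,da,\qquad\lambda(E)=\sum_{j\in\Z^s}v(E^{\rho j}).$$
We choose the multiple so that $\vol(K)=V$. Thickening each layer by a vertical cube of side $1/(n\sqrt s)$ shows that
\begin{equation}\label{thick}
\lambda(E)\le n^{2s}\vol\big(E+\tfrac1nB^n\big).
\end{equation}

Let $L_0\subset\E^h$ be a Haar random lattice of covolume one with respect to $v$. Given $L_0$, let $t_1,\ldots,t_s$ be independent uniform points of the torus $\E^h/L_0$. Let $L$ be the lattice generated by $L_0\times\{\oo\}$ and the vectors $(t_i,\rho e_i)$, where $e_1,\ldots,e_s$ is the standard basis of $\E^s$. It has covolume one with respect to $\vol$.

For a linearly independent tuple $p=(p_1,\ldots,p_l)$ of points of $L$, put
$$\Gamma(p)=\Big\{b\in\mathbb Q^l:\ \sum b_ip_i\in L\Big\}.$$
This is a lattice containing $\Z^l$. There are at most $q^l$ lattices containing $\Z^l$ with index $q$, as one sees by passing through extensions of prime index.

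\begin{lemma}\label{mean}
Let $l<h$, let $F\ge0$ be a Borel function, and let $\Gamma\supset\Z^l$ have index $q$. With sums over linearly independent $l$-tuples in $L$,
$$\Ex\sum_pF(p)=\int F\,d\lambda^l,\qquad\Ex\sum_{\Gamma(p)=\Gamma}F(p)\le q^{-h}\int F\,d\lambda^l.$$
\end{lemma}

\begin{proof}
For the first formula, fix the layers $j_1,\ldots,j_l\in\Z^s$ of the points. Both sides are invariant under the action of ${\rm GL}_l(\Z)$ on tuples. So we may assume that $j_1,\ldots,j_r$ are independent and that the other $j_i$ vanish. Given $L_0$, the first $r$ layers are independent uniform cosets of $L_0$. The tuple is linearly independent exactly when its last $l-r$ members are. To these we apply the mean value formula of Siegel and Rogers \cite{Ro55}: the expected sum over independent tuples of fewer than $h$ vectors of $L_0$ equals the integral.

For the second formula, a basis of $\Gamma$ gives $p=Np'$, where $p'$ is an independent tuple in $L$ and $N$ is a fixed integer matrix with $|\det N|=q$. Apply the first formula to $p'$ and change variables.
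\end{proof}

In particular, a set of $\lambda$-measure $o(1)$ contains no nonzero point of $L$ w.h.p. The next lemma adapts the inclusion-exclusion argument of Schmidt \cite{Sc58}.

\begin{lemma}\label{poisson}
Suppose that $E\cap(-E)=\emptyset$ and $\lambda(E)\le10k$. Let $\Pi$ be a Poisson process on $E$ with intensity $\lambda$. For every measurable family $\mathcal A$ of finite subsets of $E$,
$$\Pb(L\cap E\in\mathcal A)\le2\,\Pb(\Pi\in\mathcal A)+e^{-k}.$$
\end{lemma}

\begin{proof}
Put $\nu=\lambda(E)$ and $r=500k$. Let $N_l$ be the number of independent $l$-tuples in $L\cap E$, and let $N_l^*$ count those whose span contains a further point of $L\cap E$. We claim that
\begin{equation}\label{dep}
\Ex N_l^*\le e^{-n/8}\qquad(l\le4r).
\end{equation}
By Lemma \ref{mean}, the tuples with $\Gamma(p)\ne\Z^l$ contribute at most $\nu^l\sum_{q\ge2}q^{l-h}\le2^{-n+o(n)}$. For the others the further point is $\sum b_ip_i$ with $b\in\Z^l$. If $\max|b_i|=q\ge2$, the tuples with $\sum b_ip_i\in E$ have measure at most $q^{-h}\nu^l$. There are at most $(2q+1)^l$ such $b$, so these cases again contribute at most $2^{-n+o(n)}$.

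In the remaining cases $b\in\{0,\pm1\}^l$, and $b$ has at least two nonzero entries because $E\cap(-E)=\emptyset$. The sharp Young inequality \cite[Theorem 4.2]{LiL}, with all exponents equal to $3/2$, gives for sets in $\E^h$
$$v\otimes v\,\{(x,y)\in E_1\times E_2:\ x+y\in E_3\}\le(\sqrt3/2)^h\big(v(E_1)v(E_2)v(E_3)\big)^{2/3}.$$
Apply this to two points with nonzero coefficients, the others being fixed, and sum over the layers with Young's inequality on $\Z^s$. Each $b$ contributes at most $(\sqrt3/2)^h\nu^l$. Since $\sqrt3/2<e^{-1/7}$, (\ref{dep}) follows.

Let $\mathcal B$ be the event that $L\cap E$ has a dependent subset of at most $2r$ points. On $\mathcal B$, any independent tuple can be extended by points of that subset to a tuple counted by some $N_{l'}^*$. Thus $N_l1_{\mathcal B}\le\sum_{l'\le4r}N^*_{l'}$ for $0\le l\le2r$, where $N_0=1$.

Consider the sum $\Sigma=\sum(-1)^{|J|}$ over disjoint sets $I,J\subset L\cap E$ of at most $r$ points each, with $I\in\mathcal A$ and $I\cup J$ independent. By the last paragraph and (\ref{dep}), $\Ex(1+|\Sigma|)1_{\mathcal B}\le e^{-n/9}$. Outside $\mathcal B$, the Bonferroni inequality of even order $r$ shows that $\Sigma$ is at least the indicator of the event that $L\cap E$ belongs to $\mathcal A$ and has at most $r$ points. By Lemma \ref{mean},
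$$\Ex\Sigma\le e^\nu\,\Pb(\Pi\in\mathcal A)\sum_{j=0}^r\frac{(-\nu)^j}{j!}\le2\,\Pb(\Pi\in\mathcal A),$$
because $\nu^{r+1}/(r+1)!\le e^{-1000k}\le e^{-\nu}$. The number $\nu^{r+1}/(r+1)!$ also bounds the probability that $\mathcal B$ fails and $L\cap E$ has more than $r$ points. Adding these estimates proves the lemma.
\end{proof}

\subsection{A collar around the body}

\begin{lemma}\label{riemann}
If $H\supset K$ is a symmetric convex body with $v(H^{\oo})\le nV$, then $\lambda(H)=(1+o(1))\vol(H)$.
\end{lemma}

\begin{proof}
The function $f(a)=v(H^a)$ is even and log-concave. For $|a|\le1/9$, Lemma 1 gives $f(a)\ge v(K^a)\ge n^{-o(1)}V\ge n^{-2}\max f$. Put $\theta=9\rho\sqrt s$. For all $a$ and all $b\in[-\rho/2,\rho/2]^s$,
$$f\big((1-\theta)a+b\big)\ge f(a)^{1-\theta}f(b/\theta)^\theta\ge n^{-2\theta}f(a).$$
Therefore
$$n^{-2\theta}f\Big(\frac{\rho j+b}{1-\theta}\Big)\le f(\rho j)\le n^{2\theta}f\big((1-\theta)(\rho j+b)\big).$$
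Integrate over $b$, sum over $j$, and note that $n^\theta$ and $(1-\theta)^s$ tend to $1$.
\end{proof}

Choose an invertible $h\times h$ matrix $M$ which minimizes
$$\lambda(K+MB^h)\,|\det M|^{-1/(2h)},$$
where $MB^h$ is regarded as a horizontal set. The minimum exists, because the first factor is at least $\lambda(K)$ and grows at least linearly in $\|M\|$. This choice is a variant of Petty's position of minimal surface area \cite{Pt}. Put $B=MB^h$ and $Q=K+B$.

For $x=(x',a)$, let $\delta(x)$ be the signed distance from $M^{-1}x'$ to the boundary of $M^{-1}Q^a$. That is,
$$\delta(x)=\max_{u\in\E^h,\ |u|=1}\ \min_{y\in Q^a}\ \langle u,M^{-1}(x'-y)\rangle,$$
with $\delta(x)=\infty$ if $Q^a$ is empty. Let $u(x)$ be a measurable choice of a maximizing unit vector. The function $\delta$ is even and convex on $\E^n$, and
\begin{equation}\label{sub}
\delta(x+Mw)\ge\delta(x)+\langle u(x),w\rangle\qquad(w\in\E^h).
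\end{equation}
Put $Q_t=\{x:\delta(x)\le t\}$. Then $K\subset Q_{-1}$, $Q_0=Q$ and $Q_1=Q+B$.

\begin{lemma}\label{collar}
For $t\ge0$, $z\in\E^n$ and unit vectors $\xi\in\E^n$, the following hold.
\begin{enumerate}
\item[(i)] $\lambda(Q)\le2.1V$ and $\vol(Q)\le2.1V$.
\item[(ii)] $\lambda(Q_t)\le n^{3s}e^{3t/4}$ and $\lambda(Q_{-t})\le n^{3s}e^{-t/3}$.
\item[(iii)] $\int_{Q\setminus Q_{-d}}u(x)u(x)\tp d\lambda\preceq(2dV/n)I_h$.
\item[(iv)] $\lambda\{x\in Q+z:|\langle x-z,\xi\rangle|\ge t\}\le n^{3s}e^{-ct}$, and hence $\lambda(Q\cap(Q+z))\le2n^{3s}e^{-c|z|}$.
\item[(v)] $\lambda\{x\in Q:|x|\notin[\sqrt n/2,2\sqrt n]\}=o(1)$.
\item[(vi)] $\|M\|\le d/\sqrt n$, and hence $Q\subset(1+d/\sqrt n)K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ be the sum of the surface area measures of the bodies $M^{-1}Q^{\rho j}$, multiplied by the constant which turns the Lebesgue measure of $M^{-1}E$ into $v(E)$. Replace $M$ by $M(I_h+tH)$ with $H$ symmetric and differentiate at $t=0$. Minimality gives
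\begin{equation}\label{iso}
\int uu\tp d\sigma(u)=\frac{\lambda(Q)}{2h}I_h.
\end{equation}
So $\sigma$ has mass $\lambda(Q)/2$. This mass is the derivative at $t=1$ of $\lambda(K+tB)$, which is a convex function of $t\ge0$ by Steiner's formula. Hence $\lambda(Q)\le2\lambda(K)$ and $\lambda(Q_1)\ge\frac32\lambda(Q)$.

Lemma \ref{riemann} applies to $K$, then to $Q$, and then to $Q_1$. For $K$ this holds because $v(K^{\oo})\le\lambda(K)\le n^{3s}$ by (\ref{thick}), so that log-concavity and Lemma 1 give $v(K^a)\ge\frac12v(K^{\oo})$ for $|a|\le\rho\sqrt s$, and hence $v(K^{\oo})\le2V$. For $Q$ we have $v(Q^{\oo})\le2\lambda(K)$. For $Q_1$, the Brunn--Minkowski inequality gives $v(Q_1^{\oo})\le v(Q^{\oo})^2/v(K^{\oo})\le n^{o(1)}V$. We obtain (i) and $\vol(Q_1)\ge1.49\vol(Q)$.

The function $\vol(Q_t)$ is log-concave. Therefore $\vol(Q_t)\le2.1^t\vol(Q)$ and $\vol(Q_{-t})\le1.49^{-t}\vol(Q)$. Since $Q_{\pm t}+\frac1nB^n\subset(1+\frac1n)Q_{\pm nt/(n+1)}$, (ii) follows from (\ref{thick}).

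The nearest point map from the boundary of a convex body onto an inner parallel body does not increase area. So on each level set $\{\delta=-t\}$ the area distribution of $u(x)$ is dominated by $\sigma$. The coarea formula and (\ref{iso}) give (iii).

By (i) and Chebyshev's inequality on $K$, the slab $|\langle x,\xi\rangle|\le2$ contains at least a third of the volume of $Q$. By Lemma 1, the covariance matrix of $Q$ has norm $O(1)$. Now Lemma 1 and (\ref{thick}) give the first part of (iv), and taking $\xi=z/|z|$ gives the second. By Lemma 2, the variance of $|x|$ on $Q$ is $O(\log n)$. As $|x|^2$ has mean $n$ on $K$, the mean of $|x|$ on $Q$ is $\sqrt n+O(\sqrt{\log n})$. Concentration and (\ref{thick}) give (v).

Finally, for a unit vector $w\in\E^h$, Cauchy's projection formula and (\ref{iso}) give
$$\lambda\big(Q\setminus(Q+\sqrt h\,Mw)\big)\le\frac{\sqrt h}2\int|\langle u,w\rangle|\,d\sigma\le\frac14\lambda(Q).$$
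By (iv), $\sqrt h\,|Mw|=O(s\log n)=o(d)$. This proves (vi).
\end{proof}

\begin{lemma}\label{tips}
W.h.p.\ every $y\in L$ satisfies $|y|\le\max\{\sqrt n,\delta(y)\}\log n$.
\end{lemma}

\begin{proof}
Let $t\ge\sqrt n$ and $E=\{y\in Q_t:|y|\ge\frac14t\log n\}$. We show that $\vol(E)\le e^{-t}V$.

Suppose not. Let $X$ be uniform on $K$, and let $Y$ be its image under the optimal transport map to the uniform measure on $E$. Put $\theta=1/(t+1)$ and $Z=(1-\theta)X+\theta Y$. Convexity of $\delta$ gives $Z\in Q$. By McCann's displacement interpolation \cite{Mc}, $W_2(X,Z)=\theta W_2(X,Y)$, and the Jacobian of $X\mapsto Z$ is at least $(\vol(E)/V)^\theta\ge1/e$. So the laws of $X$ and $Z$ have density $O(1)$ with respect to the uniform probability measure on $Q$. By (\ref{W2}), $W_2(X,Z)=O(\sqrt{\log n})$. On the other hand
$$W_2(X,Z)\ge\theta\big(\tfrac14t\log n-\sqrt n\big)\ge\tfrac15\log n,$$
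which is a contradiction.

By (\ref{thick}) we get $\lambda\{y\in Q_t:|y|\ge\frac12t\log n\}\le n^{3s}e^{-t}$. The sum of these bounds over $t=2^j\sqrt n$, $j\ge0$, is $o(1)$.
\end{proof}

\section{Proof of Theorem 1 and Theorem 2}

\subsection{The deformation}

Let
$$\Omega=\big\{x\in Q\setminus Q_{-d}:\ \sqrt n/2\le|x|\le2\sqrt n,\ x_1>0\big\}.$$
By Lemma \ref{collar}(ii) and (v), w.h.p.\ every nonzero point of $L\cap Q$ lies in $\pm\Omega$. Put
$$S=\lceil V/m\rceil,\qquad\tau=\sqrt n/\log^6n,\qquad\text{so that}\qquad\tau/S\ge n^{\varepsilon/2}.$$
By Lyapunov's convexity theorem, $\Omega$ can be divided into {\it cells} $\Omega_1,\ldots,\Omega_S$ which share the $\lambda$-integrals of $1$, $u(x)u(x)\tp$ and $xx\tp$ equally. Lemma \ref{collar}(i), (iii) and (iv) give
\begin{equation}\label{cell}
\lambda(\Omega_i)\le1.1m,\qquad\int_{\Omega_i}u(x)u(x)\tp d\lambda\preceq I_h,\qquad\int_{\Omega_i}xx\tp d\lambda\preceq2d^2mI_n\preceq nI_n.
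\end{equation}
For a finite set $X\subset\Omega_i$, define the $h\times n$ matrix
$$T_i(X)=\frac{5d}n\Big(\sum_{x\in X}u(x)x\tp-\int_{\Omega_i}u(x)x\tp d\lambda\Big).$$
Finally, put
$$X_i=L\cap\Omega_i,\qquad T=\sum_{i=1}^ST_i(X_i),\qquad A=MT,\qquad\Lambda=(I_n+A)L.$$
Here $A$ is regarded as a linear map of $\E^n$ with horizontal values.

Let $G$ denote a standard Gaussian vector in $\E^h$, and let $\Pi_i$ be a Poisson process on $\Omega_i$ with intensity $\lambda$. If $\Pi$ is a Poisson process with finite intensity $\mu$ and $w(x)$ are vectors of length at most one in dimension at most $n$, then
\begin{equation}\label{GT}
\Ex\exp\Big\|\sum_{x\in\Pi}w(x)w(x)\tp\Big\|\le n\exp\Big((e-1)\Big\|\int ww\tp d\mu\Big\|\Big).
\end{equation}
This is the usual matrix Chernoff bound. To obtain it, condition on the number of points, and apply the Golden--Thompson inequality together with $\exp(ww\tp)\preceq I+(e-1)ww\tp$.

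\begin{lemma}\label{expo}
Let $|y|\le\sqrt n\log n$, and let $N$ be a seminorm on $\E^h$ with $\Ex N(G)\le1$. Then
$$\Ex\exp\big(\tau N(T_i(\Pi_i)y)\big)\le n^2.$$
\end{lemma}

\begin{proof}
The assumption implies $N(w)\le2|w|$. Put $b=d\sqrt n\log n$ and $\theta=5d\tau/n$, so that $\theta b=5/\log n$. Write $\tau T_i(\Pi_i)y=\theta(Z'+Z'')$, where $Z'$ and $Z''$ are the centered sums of $\langle x,y\rangle u(x)$ over the points with $|\langle x,y\rangle|\le b$ and $|\langle x,y\rangle|>b$, respectively. They are independent.

By Lemma \ref{collar}(iv), $\lambda\{x\in\Omega:|\langle x,y\rangle|>tb\}\le e^{-t}$ for $t\ge1$. So the formula for the Laplace functional of a Poisson process gives $\Ex e^{\theta N(Z'')}=O(1)$.

For $Z'$, subtract an independent copy. The result is a sum with random signs over a Poisson process of twice the intensity. Replace the signs by $\sqrt{\pi/2}$ times independent standard Gaussian variables. By Jensen's inequality, neither step decreases $\Ex e^{\theta N(\cdot)}$. Given the points, we now have a Gaussian vector with covariance at most $4b^2UI_h$, where $U=\|\sum u(x)u(x)\tp\|$. Gaussian concentration gives $\Ex e^{aN(G)}\le e^{a+2a^2}$. Taking $a=2\theta b\sqrt U$, we get
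$$\Ex e^{\theta N(Z')}\le\Ex e^{1+U}=O(n)$$
by (\ref{cell}) and (\ref{GT}).
\end{proof}

\subsection{The packing property}

\begin{lemma}\label{pack}
W.h.p.\ the following hold.
\begin{enumerate}
\item[(i)] Each $X_i$ is linearly independent and has at most $2m$ points.
\item[(ii)] $\|T\|\le n^{-\varepsilon/2}$, $\|A\|\le n^{-1/2}$ and $\det(I_n+A)=1+o(1)$.
\item[(iii)] $\Lambda\cap K=\{\oo\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first consider $\Pi_i$ in place of $X_i$. Each of the following statements holds with probability $1-O(n^{-2})$.

The set $\Pi_i$ has at most $2m$ points and is linearly independent. By (\ref{GT}), applied to $u(x)$ and to $x/(2\sqrt n)$, we have $\|\sum u(x)u(x)\tp\|\le4\log n$ and $\|\sum xx\tp\|\le16n\log n$. With (\ref{cell}) and the Cauchy--Schwarz inequality this gives $\|T_i(\Pi_i)\|\le n^{-1/2}\log^4n$. Since $|\langle Mu(x),x\rangle|\le2d$ on $\Omega$, Bernstein's inequality gives $|\tr MT_i(\Pi_i)|\le10d^2n^{-1/2}$.

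By Lemma \ref{poisson}, w.h.p.\ the same statements hold for all $X_i$. This proves (i). Summing over $i$ gives $\|T\|\le n^{-\varepsilon/2}$ and $\tr A=o(1)$. By Lemma \ref{collar}(vi), $n\|A\|^2=o(1)$. As $\log\det(I_n+A)=\tr A+O(n\|A\|^2)$, (ii) follows.

Let $E=\{y\in Q_{\sqrt n}:|y|\le\sqrt n\log n,\ y_1>0\}$. We claim that w.h.p.
\begin{equation}\label{cross}
\big|\big\langle u(y),T_i(X_i\setminus\{y\})y\big\rangle\big|<\frac{\max\{1,\delta(y)\}}S\qquad\text{for all $y\in L\cap E$ and all $i$.}
\end{equation}
By Lemma \ref{collar}(ii), $E$ can be divided into at most $e^{\sqrt n}$ sets $E'$ with $\lambda(E')\le1$. Apply Lemma \ref{poisson} to each $\Omega_i\cup E'$. In the Poisson model use Mecke's formula, and then Lemma \ref{expo} with $N(w)=|\langle u(y),w\rangle|$. The probability that (\ref{cross}) fails is at most
$$2Sn^2\int_E\exp\big(-n^{\varepsilon/2}\max\{1,\delta(y)\}\big)\,d\lambda(y)+Se^{\sqrt n-k}.$$
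This is $o(1)$ by Lemma \ref{collar}(ii).

Now let $y\in L\setminus\{\oo\}$. Almost surely $y_1\ne0$, so we may assume $y_1>0$. Since $K\subset Q_{-1}$, it suffices to show that $\delta(y+Ay)>-1$. This is clear if $\delta(y)=\infty$, because $Ay$ is horizontal. In the other cases we use (\ref{sub}) with $w=Ty$.

If $\delta(y)>\sqrt n$, then $|Ty|<\delta(y)$ by (ii) and Lemma \ref{tips}. If $0<\delta(y)\le\sqrt n$, then $y\in E$ and $y$ lies in no $X_i$, so (\ref{cross}) gives
$$\delta(y+Ay)>\delta(y)-\max\{1,\delta(y)\}\ge-1.$$
If $\delta(y)\le0$, then $y\in\Omega$. Its own term contributes $5d|y|^2/n\ge5d/4$ to $\langle u(y),Ty\rangle$. Hence $\delta(y+Ay)>-d+5d/4-1>-1$.
\end{proof}

\subsection{Covering by many independent points}

Define $\eta$ by $\eta^nV=n^{1+\varepsilon}$, and put $K'=\eta K$ and $K''=(\eta+\frac1n)K$. Then $1-\frac{\log n}n\le\eta\le1-\frac1n$. We shall cover with the following part of $K'$, whose points tolerate a small perturbation:
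$$W=\big\{y\in K':\ |y|\le2\sqrt n,\ \Pb(y+10^{-3}MG\in K')\ge0.9\big\},\qquad W^+=W+\tfrac1nK.$$
The set $W$ is convex by Pr\'ekopa's theorem.

The derivative of $\vol(K+tB)$ at $t=0$ is at most $\vol(Q)-\vol(K)\le1.1V$. Applying Cauchy's projection formula in each section, we get $\Ex\vol(K\setminus(K-\beta MG))\le\beta V$ for $\beta>0$. Take $\beta=10^{-3}/\eta$. Markov's inequality, together with Lemma 2 for the condition on $|y|$, gives
$$\vol(W)\ge0.9\vol(K').$$

Points close to the origin will need special halves of $W$. Put $R=\log^6n$ and $\alpha=R^{-2}$. By Lemma 3 there is a set $\mathcal N\subset RB^n$ of at most $\exp(n^{0.9})$ points with $RB^n\subset\mathcal N+\alpha K$. For each $e\in\mathcal N$ with $\|e\|_K\ge1-2\alpha$, choose $\xi_e$ such that $|\langle\xi_e,\cdot\rangle|\le1$ on $K$ and $\langle\xi_e,e\rangle=\|e\|_K$. Put
$$W_e=\{y\in W:\ \langle\xi_e,y\rangle\ge5\alpha\}.$$
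Since $|\xi_e|\ge1/(2R)$, Lemma 1 shows that the slab $0\le\langle\xi_e,y\rangle\le5\alpha$ contains a fraction $O(1/R)$ of $K'$. Hence $\vol(W_e)\ge\frac13\vol(K')$.

Let $\mathcal W$ be the family consisting of $W$ and all the $W_e$. Let $\mathcal G=\rho n^{-2}\Z^n$. The heights of the points of this grid fall into $n^{2s}$ classes modulo $\rho\Z^s$.

\begin{lemma}\label{robust}
W.h.p.\ $L\cap\frac12K=\{\oo\}$ and, for all $z\in\mathcal G$ and $W'\in\mathcal W$, the set $z+W'+\frac1nK$ contains $k$ linearly independent points of $L$.
\end{lemma}

\begin{proof}
The first assertion follows from (\ref{thick}). Fix $W'$ and the class of the height $a$ of $z$.

The density of the vertical marginal of $W'$ is at most three times that of $K'$. By Lemma 1, the eigenvalues of its covariance matrix lie between two positive absolute constants. So this density is at least $c^s$ on a ball of radius $c$. The sections of $W'$ over this ball have $v$-measure at least $\frac13(c\rho)^sn^{1+\varepsilon}\ge10k$. Choose $j\in\Z^s$ such that the $2^s$ heights
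$$a_\omega=\rho(j+\omega)-a,\qquad\omega\in\{0,1\}^s,$$
lie in the ball. They can be chosen to depend only on $W'$ and the class of $a$.

Let $U_\omega$ be the set of $x\in\E^h/L_0$ for which $(L_0-x)\cap(W')^{a_\omega}$ does not contain $k+1$ affinely independent points. For uniform $x$, the set $L_0-x$ has the same law as the layer of $L$ at height $\rho e_1$. Apply Lemma \ref{poisson} to a subset of the section of measure $10k$, placed in that layer. It gives $\Ex v(U_\omega)\le2e^{-k}$.

Starting from the sets $U_\omega$, define successively
$$U_{\omega_{i+1}\ldots\omega_s}=U_{0\omega_{i+1}\ldots\omega_s}\cap\big(U_{1\omega_{i+1}\ldots\omega_s}+t_i\big),\qquad i=1,\ldots,s.$$
The mean over $t_i$ of the measure of this intersection is the product of the measures of the two sets. By Markov's inequality, each of the following bounds fails with probability at most $e^{-k/4}$: an initial set has measure at most $2e^{-3k/4}$, and an intersection has measure at most $e^{k/4}$ times the product. Over all $W'$ and all classes there are $e^{o(k)}$ such bounds, so w.h.p.\ all of them hold. By induction, the last set $U=\bigcap_\omega(U_\omega+\sum\omega_it_i)$ satisfies
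$$e^{k/4}v(U)\le\big(2e^{-k/2}\big)^{2^s}<n^{-2n}.$$

For $x$ outside a translate of $U$, the set $(x,a)+W'$ contains $k+1$ affinely independent points of $L$. The set $\frac1nK^{\oo}$ has $v$-measure at least $n^{-n}$, and it injects into the torus because $L\cap\frac12K=\{\oo\}$. So no translate of it lies in $U$. Hence every $z$ of height $a$ differs from such a point $(x,a)$ by a vector of $\frac1nK$.
\end{proof}

\subsection{Linear relations with the short vectors}

Put $Q^*=(1+\frac1n)Q$ and
$$D=\big\{e:\ \vol(Q^*\cap(Q^*+e))\ge e^{-n/1000}\vol(Q^*)\big\}.$$
This is a symmetric convex body by the Brunn--Minkowski inequality. For $e\in tQ^*$ the intersection contains a translate of $(1-t/2)Q^*$. Thus $10^{-3}K\subset D\subset3K$. By (\ref{thick}),
\begin{equation}\label{overlap}
\lambda\big((Q+x)\cap(Q+y)\big)\le n^{3s}e^{-n/1000}\qquad\text{if }x-y\notin D.
\end{equation}

Moreover, $\vol(D)\le5^{-n}\vol(Q^*)$. Indeed, by the Riesz rearrangement inequality \cite[Theorem 3.7]{LiL}, the mean of $\vol(Q^*\cap(Q^*+e))/\vol(Q^*)$ over any set of volume $5^{-n}\vol(Q^*)$ is at most the corresponding mean for $B^n$ over $\frac15B^n$. The set $B^n\cap(B^n+e)$ lies in a ball of radius $(1-|e|^2/4)^{1/2}$. Splitting at $|e|=1/10$, we see that the latter mean is at most $2^{-n}+e^{-n/800}<e^{-n/1000}$. It follows from (\ref{thick}) that $\lambda(4D)=o(1)$. So w.h.p.
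\begin{equation}\label{sep}
L\cap4D=L\cap\tfrac12K=\{\oo\}.
\end{equation}

Call a point $z$ {\it reduced} if $z+D$ contains no nonzero point of $L$. For a linearly independent sequence $p_1,\ldots,p_l$ in $L$, call an index $i$ {\it special} if
$$\lin(p_1,\ldots,p_i)\setminus\lin(p_1,\ldots,p_{i-1})$$
contains a point of $L\cap\Omega$ other than $p_i$. Put $r=\lceil10^5\log n\rceil$.

\begin{lemma}\label{special}
Fix $z\in\E^n$ and put $E=\Omega\cup((z+K)\setminus Q)$. The following event has probability at most $n^{-8n}$: $(\ref{sep})$ holds, $z$ is reduced, and some independent sequence of at most $k$ points of $L\cap E$ has $r$ special indices.
\end{lemma}

\begin{proof}
Note that $\lambda(E)\le n^{3s}$. We apply Lemma \ref{mean} for each length $l\le k$ and each value $\Gamma$ of $\Gamma(p)$. The lattices $\Gamma$ of index $q>n^{10}$ contribute at most
$$n^{3sk}\sum_{q>n^{10}}q^{k-h}\le n^{-9n}.$$

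Fix $\Gamma$ of index at most $n^{10}$, and let $\Gamma_i$ consist of its vectors supported on the first $i$ coordinates. The index of $\Gamma$ is the product of the indices $[\Gamma_i:\Gamma_{i-1}+\Z e_i]$. So these equal $1$ for all but at most $15\log n$ values of $i$. Consider an $i$ for which this index is $1$, and fix $p_1,\ldots,p_{i-1}$. They determine the lattice
$$H=\Big\{\sum b_jp_j:\ b\in\Gamma_{i-1}\Big\}$$
of rank less than $k$. On our event $H\subset L$. So we need only integrate over tuples for which $H$ has no nonzero point in $\frac12K$, in $D$ or in $z+D$.

The index $i$ is special only if $bp_i+w\in\Omega$ for an integer $b\ne0$ and some $w\in H$, with $(b,w)\ne(1,\oo)$. We bound the measure of the set of such $p_i\in E$. For given $b$, the vector $w$ lies in one of two translates of $4|b|K$. A volume comparison in the span of $H$ shows that there are at most $2(33|b|)^k$ choices of $w$. There are three cases.

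If $|b|\ge2$, each $w$ accounts for measure at most $|b|^{-h}\lambda(\Omega-w)\le|b|^{-h}n^{3s}$.

The case $(b,w)=(-1,\oo)$ does not occur, because $E\cap(-\Omega)=\emptyset$.

If $b=\pm1$ and $w\ne\oo$, then $p_i$ lies in $Q-bw$ and also in $Q$ or in $Q+z$. Neither $bw$ nor $z+bw$ belongs to $D$, so (\ref{overlap}) applies.

Altogether the measure is at most $e^{-n/2000}$. Now choose the set of special indices and integrate over $p_l,\ldots,p_1$ in turn. Since $\sum_qq^{k-h}\le2$, the lattices $\Gamma$ of small index contribute at most
$$2^{k+1}n^{3sk}\exp\big(-(r-15\log n)n/2000\big)\le n^{-9n}.$$
Summing over $l$ proves the lemma.
\end{proof}

\subsection{The covering property}

For $y\in W^+$, let $N_y$ be the norm on $\E^h$ with unit ball $\{w:y\pm Mw\in K''\}$. By the definition of $W$, this ball contains $10^{-3}G$ with probability at least $0.8$. The mean of a norm of a Gaussian vector is at most a constant times its median. So there is an absolute constant $0<c_0\le1$ with $\Ex c_0N_y(G)\le1$. For finite $X\subset\Omega_i$, define
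$$\psi_i(X,y)=c_0\tau\min\big\{1,N_y(T_i(X)y)\big\},\qquad J_i(X,z)=\int_{z+W^+}e^{\psi_i(X,p-z)}\,d\lambda(p).$$
Lemmas \ref{poisson} and \ref{expo} give $\Ex e^{\psi_i(X_i,y)}\le2n^2+e^{\tau-k}$. Hence $\Ex J_i(X_i,z)\le n^{3s}$. The integral depends on $z$ only through the class of its height. By Markov's inequality, w.h.p.
\begin{equation}\label{J}
J_i(X_i,z)\le n^{6s}\qquad\text{for all $i$ and all $z\in\mathcal G$}.
\end{equation}

For $z\in\mathcal G\cap7K$, consider three bad events.

\medskip\noindent
{\bf (a)} We have $|z|>R$, and $Q\cap(z+K)$ contains at least $k/2$ independent points of $L$.

\smallskip
By Lemma \ref{collar}(iv) this set has $\lambda$-measure at most $\exp(-\log^5n)$. By Lemma \ref{mean} the probability is at most $n^{-8n}$.

\medskip\noindent
{\bf (b)} For some $i$ there are a set $X\subset L\cap\Omega_i$ of at most $2m$ points and a set $Y'\subset L\cap(z+W^+)$ of $m$ further points, such that $X\cup Y'$ is linearly independent and
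$$J_i(X,z)\le n^{6s},\qquad\sum_{p\in Y'}\psi_i(X,p-z)\ge n^{1+\varepsilon/3}.$$

Apply Lemma \ref{mean} and integrate over $Y'$ first. The probability is at most
$$S\sum_{l\le2m}(2m)^l\,n^{6sm}\exp\big(-n^{1+\varepsilon/3}\big)\le n^{-8n}.$$

\noindent
{\bf (c)} The event of Lemma \ref{special} occurs.

\medskip
The set $\mathcal G\cap7K$ has at most $n^{4n}$ points, so w.h.p.\ none of these events occurs. We now fix a lattice $L$ for which this is the case, and for which (\ref{sep}), (\ref{J}) and the conclusions of Lemmas \ref{pack} and \ref{robust} hold.

\begin{lemma}\label{cover}
If $z\in\mathcal G\cap7K$ is reduced, then $z+Az\in\Lambda+K''$.
\end{lemma}

\begin{proof}
If $|z|\le R$ and $\|z\|_K\le1-\alpha$, then $\|z+Az\|_K\le1-\alpha+R/\sqrt n\le\eta$ and we are done.

In all other cases there is a set $Y$ of at least $k/2$ linearly independent points of $L$ in $(z+W^+)\setminus Q$. For $|z|>R$ this follows from Lemma \ref{robust}, since (a) does not occur. For $|z|\le R$ and $\|z\|_K>1-\alpha$, choose $e\in\mathcal N$ with $\|z-e\|_K\le\alpha$. On the set $z+W_e+\frac1nK$ we have
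$$\langle\xi_e,\cdot\rangle\ge(1-3\alpha)+5\alpha-\frac1n>1+\frac d{\sqrt n}.$$
So this set misses $Q$ by Lemma \ref{collar}(vi), and Lemma \ref{robust} provides $Y$.

Suppose that $z+Az\notin\Lambda+K''$. For $p\in Y$ and $y=p-z$ we then have $y+MTy\notin K''$, so $N_y(Ty)>1$. The triangle inequality gives
\begin{equation}\label{lost}
\sum_{i=1}^S\psi_i(X_i,p-z)\ge c_0\tau\qquad\text{for all }p\in Y.
\end{equation}
We build an independent sequence of points of $Y\cup(L\cap\Omega)$ in $r$ rounds. Each round adds at most $3m$ points and at least one special index. Since $3mr\le k/4$, this produces the event (c), which is a contradiction.

Let $F$ be the span of the sequence built so far. As $\dim F\le k/4$, we can choose a set $Y'\subset Y$ of $m$ points which are linearly independent modulo $F$. By (\ref{lost}), there is an $i$ with
$$\sum_{p\in Y'}\psi_i(X_i,p-z)\ge\frac{c_0\tau m}S\ge n^{1+\varepsilon/3}.$$
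Since (\ref{J}) holds and (b) does not occur, the set $X_i\cup Y'$ is linearly dependent. The set $X_i$ is independent, so a relation cannot involve only points of $X_i\cap F$. Hence $(X_i\setminus F)\cup Y'$ is dependent modulo $F$.

Append the points of $Y'$ to the sequence. Then append the points of $X_i\setminus F$ one at a time, stopping just before the first point $x$ which already lies in the span. This $x$ belongs to $L\cap\Omega$, is not a member of the sequence, and does not lie in $F$. Therefore one of the indices added in this round is special.
\end{proof}

It remains to pass from the grid to the whole space. Every point of $\E^n$ is within distance $n^{-3/2}$ of $\mathcal G$. So Lemma \ref{robust} implies $L+2K=\E^n$.

Given a coset of $L$, choose a representative $x$ in $2D$ if there is one, and in $2K$ otherwise. Let $z$ be a grid point with $|x-z|\le n^{-3/2}$. Then $z\in7K$ and $x-z\in D$. If $w\in L\cap(z+D)$, then $x-w\in2D$. By our choice of representative, $x\in2D$ as well. Thus $w\in4D$, and $w=\oo$ by (\ref{sep}). So $z$ is reduced. Since $|(I_n+A)(x-z)|\le1/n$, Lemma \ref{cover} gives $x+Ax\in\Lambda+(\eta+\frac2n)K$. We conclude that
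$$\Lambda+\Big(\eta+\frac2n\Big)K=\E^n.$$

Recall that $K=2C$. By Lemma \ref{pack}, $C+\Lambda$ is a packing of density $(1+o(1))n^{3/2-\varepsilon}2^{-n}$. With $\gamma=2\eta+4/n$, the family $\gamma C+\Lambda$ is a covering of density $(e^2+o(1))n^{1+\varepsilon}$. Running the argument with $\varepsilon/2$ in place of $\varepsilon$ proves Theorem 2.

The quotient of the two densities in Theorem 2 is $\gamma^n$. Hence
$$\gamma^*(C)\le2n^{-(1/2-2\varepsilon)/n}=2-\big(1-4\varepsilon+o(1)\big)\frac{\log n}n.$$
As $\varepsilon$ is arbitrary, Theorem 1 is proved. \qed

\section{Proof of Theorem 3}

Let $P$ be an $n$-dimensional convex body and put $C=\frac12(P-P)$. Two translates $P+x$ and $P+y$ have a common interior point exactly when $x-y$ lies in the interior of $2C$. The same is true of $C+x$ and $C+y$.

For $n\ge n_0$, Theorem 1 gives a lattice $\Lambda$ and a number $\gamma<2$ such that $C+\Lambda$ is a packing and $\gamma C+\Lambda$ is a covering. Then $P+\Lambda$ is a packing. For any $x\in\E^n$ there is $w\in\Lambda$ with $x-w\in\gamma C$, so $P+x$ overlaps $P+w$. Therefore the packing is saturated. \qed

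\end{document}
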